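# A discrete Howe–Moore group, and a counterexample to Bergelson's conjecture on recurrence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an infinite finitely generated group all of whose ergodic probability-preserving actions are mixing. Equivalently, it has the Howe–Moore property. All of its minimal actions are also topologically mixing. In this group every infinite set is both a set of nice recurrence and a set of topological recurrence. The group is not amenable, so this disproves Bergelson's conjecture that amenable groups are the only groups in which measurable recurrence implies topological recurrence.

## 1. Introduction

Let $G$ be a countable group. A set $R\subseteq G\setminus\{1\}$ is a set of

- *nice recurrence* if $\sup_{r\in R}m(A\cap rA)\ge m(A)^2$ for every probability-preserving action on a space $(X,m)$ and every measurable $A$;
- *measurable recurrence* if, in the same setting, $m(A)>0$ implies $m(A\cap rA)>0$ for some $r\in R$;
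- *topological recurrence* if, for every minimal action on a compact space and every nonempty open $U$, some $r\in R$ satisfies $U\cap rU\neq\emptyset$.

In $\mathbb Z$ each property implies the next, and both implications are strict, by Forrest [Fo] and Kříž [Kr]. Chapman [Ch] recently proved that sets of nice recurrence are partition regular. Farhangi and Rodríguez Martín [FR] did so independently for all countable groups. Both proofs express nice recurrence through matrix coefficients of unitary representations.

We ask how much of this hierarchy survives in a general group. In particular, can *every* infinite set be recurrent in every sense? This leads to two old problems.

**Discrete Howe–Moore groups.** A locally compact group has the *Howe–Moore property* if the coefficients of every unitary representation without nonzero invariant vectors vanish at infinity. Equivalently, every ergodic probability-preserving action is mixing [Sc], [CCLTV].

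The known noncompact examples include simple Lie groups with finite centre and their analogues over local fields [HM], groups acting on trees [LM], and the complete Kac–Moody groups of Caprace and Thom [CT]. None of them is discrete. The question whether an infinite discrete example exists goes back to Schmidt [Sc]. Such a group must be finitely generated with all proper subgroups finite [CCLTV, §3]. Olshanskii's method [Ol] produces groups of this kind with property (T), but as noted in [CCLTV], essentially nothing more was known about their unitary representations.

**Bergelson's conjecture.** In an amenable group, measurable recurrence implies topological recurrence, because minimal actions carry invariant measures of full support. Bergelson [Be] conjectured that this implication characterises amenability. See [DLMS] and [KS] for recent restatements.

We settle both problems. Write $\lambda$ for the regular representation.

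**Theorem A.** *Every non-elementary torsion-free hyperbolic group, for example the free group of rank two, has a non-amenable quotient $G$ with the following properties.*

1. *$G$ has the Howe–Moore property. Thus every ergodic probability-preserving action of $G$ is mixing.*
2. *Every minimal action of $G$ on a compact Hausdorff space is topologically mixing: for nonempty open $U,V$, we have $gU\cap V\ne\emptyset$ for all but finitely many $g$.*
3. *If $\pi$ is a unitary representation without nonzero invariant vectors and $\nu$ is a finitely supported probability measure on $G$, then $\|\pi(\nu)\|\le\|\lambda(\nu)\|^{1/800}$.*

**Corollary B.** *For this group $G$ and $R\subseteq G\setminus\{1\}$, the following are equivalent: $R$ is infinite; $R$ is a set of nice recurrence; $R$ is a set of measurable recurrence; $R$ is a set of topological recurrence. In particular, Bergelson's conjecture is false.*

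### Method

The group is a limit of hyperbolic groups. Suppose a measure $\mu$ has small norm in the regular representation. We label a Ramanujan graph randomly according to $\mu$, and perform a Dehn filling along the resulting free subgroup. This gives $\mu$ a large spectral gap in every representation. The idea comes from Gromov's random groups and Silberman's addendum [Gr]; see also [AD].

The main difficulty is that there are uncountably many infinite sequences to control, and only countably many steps. Suppose that $\pi(g_n)\to S\neq0$ weakly. Then $SS^*S\ne0$ is an iterated weak limit of operators $\pi(ahb)$. It therefore suffices to show that, for distinct $a_1,\dots,a_d$ and distinct $b_1,\dots,b_d$, the average of the elements $a_ihb_i$ has small norm *for all but finitely many $h$*. These are countably many requirements, each involving infinitely many inequalities. Sections 3 and 4 show that our quotients preserve all of these inequalities at once. For a single measure, the stability of the spectral radius under random quotients was studied by Ollivier [Oll].

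## 2. Preliminaries

### 2.1. Norms

A *measure* is a finitely supported probability measure on a group. Put $\check\nu(g)=\nu(g^{-1})$. A measure is *admissible* if it is symmetric and its support generates the group. For a right $G$-set $Z$, let $\|\nu\|_Z$ be the norm of the operator $u\mapsto\sum_g\nu(g)u(\,\cdot\,g)$ on $\ell^2(Z)$. Thus $\|\nu\|_G=\|\lambda(\nu)\|$. Elements and measures keep their names in quotients. We use the following standard facts.

**(N1)** We have $\|\nu\|_Z^2=\|\nu*\check\nu\|_Z$, and $\|\nu^{*j}\|_Z=\|\nu\|_Z^j$ for symmetric $\nu$. The norm is $1$-Lipschitz in $\nu$ for the $\ell^1$ distance.

**(N2)** For symmetric $\nu$, we have $\|\nu\|_G=\sup_j\nu^{*2j}(1)^{1/2j}$. Hence, if $G_\infty$ is the direct limit of surjections $G_0\to G_1\to\cdots$, then $\|\nu\|_{G_n}$ increases to $\|\nu\|_{G_\infty}$ for every measure $\nu$.

**(N3)** For admissible $\nu$ and $H\le G$, we have $\|\nu\|_{H\backslash G}=\lim_j\nu^{*2j}(H)^{1/2j}$. Moreover, $\|\nu\|_G<1$ if and only if $G$ is non-amenable.

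**(N4)** If $H$ is amenable, then $\|\nu\|_{H\backslash G}=\|\nu\|_G$ for every measure $\nu$.

### 2.2. Hyperbolic geometry

Our references are [BH] and [CDP]. We take hyperbolicity constants $\delta\ge1$ large enough that triangles are $\delta$-thin and Gromov products satisfy
$$(x|z)_o\ge\min\{(x|y)_o,(y|z)_o\}-\delta .$$
We use the Morse lemma and the local-to-global principle for quasi-geodesics. We also use the *logarithmic estimate* [BH, III.H.1.6]: a geodesic lies within $\delta\log_2 n+1$ of any path of length $n\ge1$ with the same endpoints.

**Lemma 2.1.** *Let $x_0,\dots,x_m$ be points. Put $e_i=(x_{i-1}|x_{i+1})_{x_i}$ for $0<i<m$, and $e_0=e_m=0$. If $A>2\delta$ and $d(x_i,x_{i+1})\ge e_i+e_{i+1}+A$ for all $i$, then $d(x_0,x_m)\ge m(A-2\delta)$.*

*Proof.* By induction, $(x_0|x_{i+1})_{x_i}\le e_i+\delta$. Indeed, the previous case gives
$$(x_0|x_{i-1})_{x_i}=d(x_{i-1},x_i)-(x_0|x_i)_{x_{i-1}}>e_i+\delta,$$
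and the four-point inequality then gives the claim. Hence
$$d(x_0,x_{i+1})\ge d(x_0,x_i)+d(x_i,x_{i+1})-2e_i-2\delta .$$
Sum over $i$. ∎

Let $\mathcal C$ be the class of non-elementary hyperbolic groups in which **every nontrivial element of finite order has odd order and finite centraliser**. For $G\in\mathcal C$, fix a word metric and let $B(n)$ be its ball of radius $n$.

**Lemma 2.2.** *Let $G\in\mathcal C$.*

1. *Every element $u$ of infinite order lies in a malnormal quasiconvex infinite cyclic subgroup $E(u)$, which contains the centraliser of $u$.*
2. *If $x^2=y^2$, then $x=y$.*
3. *For $t\ne1$, the equation $w^{-1}tw=t'$ has $O(n)$ solutions $w\in B(n)$, uniformly in $t$ and $t'$.*

*Proof.* The maximal virtually cyclic subgroup $E(u)$ containing $u$ is almost malnormal and quasiconvex, and contains the centraliser of $u$. A finite normal subgroup of $E(u)$ is centralised by a power of $u$, so it is trivial. There are no involutions, so $E(u)\cong\mathbb Z$. This proves (1).

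In (2), either $x$ and $y$ have odd order and are the same power of $x^2$, or both lie in $E(x^2)\cong\mathbb Z$.

In (3), the solutions, if any, form a coset of the centraliser of $t$, which is finite or infinite cyclic. In a hyperbolic group, finite subgroups have bounded order. Stable lengths of elements of infinite order are bounded away from zero. The estimate follows. ∎

### 2.3. Patterns

A *pattern* of size $d\ge2$ is a tuple $\tau=(a_1,\dots,a_d;b_1,\dots,b_d)$ of group elements. Its *junctions* are the elements $a_i^{-1}a_j$ and $b_ib_j^{-1}$ with $i\ne j$. It is a *torsion pattern* if all its junctions are nontrivial and of finite order. Put
$$\nu_{\tau,h}=\frac1d\sum_{i=1}^d\delta_{a_ihb_i}.$$
An *$h$-word* is a product
$$h\,t_1\,h^{-1}\,t_2\,h\,t_3\cdots h^{-1}\,t_{2m},\qquad m\ge1,$$
where the $t_j$ are junctions. For any subgroup $H\le G$, including the trivial one,
$$\text{if no $h$-word is conjugate into $H$, then}\quad\|\nu_{\tau,h}\|_{H\backslash G}\le 2/\sqrt d. \tag{2.1}$$
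Indeed, form the bipartite graph on two copies of $H\backslash G$ that joins $z$ to $za_ihb_i$ for each $i$. A cycle would give an $h$-word fixing a coset. So the graph is a $d$-regular forest, and its adjacency operator has norm $2\sqrt{d-1}$.

**Lemma 2.3.** *Given $\delta,c$ and a positive integer $R$, there are $L,K$ with the following property. Let a group act on a $\delta$-hyperbolic graph with base vertex $o$, and write $|g|=d(o,go)$. Suppose every junction $t$ of $\tau$ satisfies $|t|\le c$ and*
$$d(y,ty)>3c+4\delta\quad\text{for every vertex $y$ with }d(o,y)=R. \tag{2.2}$$
*Let $|h|\ge L$. Read an $h$-word periodically, using a geodesic for each factor. Then the resulting bi-infinite path is a $(K,K)$-quasi-geodesic. In particular, every $h$-word is nontrivial.*

*Proof.* We first show that $(x|tx)_o<R$ for every vertex $x$. Otherwise, take $y\in[o,x]$ at distance $R$ from $o$. We have $(y|x)_o=R$ and $(tx|ty)_o\ge R-c$, so $(y|ty)_o\ge R-c-2\delta$. This gives $d(y,ty)\le3c+4\delta$, contrary to (2.2).

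Consider a junction segment together with its two neighbouring segments. After translation, this path passes through $x,o,to,tx$, where $x=h^{\pm1}o$. Its length is at most $2|h|+c$, while $d(x,tx)\ge2|h|-c-2R$. So every subpath of length less than $|h|$ is a $(1,2c+2R)$-quasi-geodesic. The local-to-global principle finishes the proof. ∎

The lemma applies to any torsion pattern in the Cayley graph of $G\in\mathcal C$. Indeed, $d(g,tg)=|g^{-1}tg|$ tends to infinity with $g$, because $t$ has finite centraliser. By (2.1),
$$\|\nu_{\tau,h}\|_G\le2/\sqrt d\quad\text{for all but finitely many }h\in G. \tag{2.3}$$

## 3. Dehn filling

Let $G$ be hyperbolic, and let $H$ be an infinite proper malnormal quasiconvex subgroup. Then $G$ is hyperbolic relative to $H$ [Bo, Theorem 7.11].

Choose a finite generating set of $G$ containing one of $H$. The *cusped graph* $X$ of [GM] has vertex set $G\times\mathbb Z_{\ge0}$. The second coordinate is the *depth*. At depth zero, $X$ is the Cayley graph. There are edges from $(g,n)$ to $(g,n+1)$, and from $(g,n)$ to $(gh,n)$ for $h\in H$ with $0<|h|_H\le2^n$.

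This graph is locally finite, and $G$ acts freely on its vertices. Along a path that avoids depth zero, the first coordinate stays in one coset $gH$. Put $o=(1,0)$.

For $N\trianglelefteq H$, put
$$Q=G/\langle\!\langle N\rangle\!\rangle,\qquad X_Q=\langle\!\langle N\rangle\!\rangle\backslash X .$$
A statement holds *for deep $N$* if it holds whenever $N$ avoids some fixed finite subset of $H\setminus\{1\}$.

**Theorem 3.1 (Dehn filling).** *Any given finite subset of $G$ injects into $Q$ for deep $N$. For deep $N$ of finite index in $H$, the group $Q$ is hyperbolic. There is a single $\delta$ such that $X$ and $X_Q$ are $\delta$-hyperbolic for all deep $N$.*

The first two assertions are [Os, Theorem 1.1 and Corollary 1.2]; see also [GM]. The third is [AGM, Proposition 2.3]; see the appendix of [Ag] for groups with torsion.

The first assertion has the following consequence, which we call *local isometry*. For fixed $R$ and deep $N$, the projection $X\to X_Q$ is an isometry between the balls of radius $R$ about $o$. This is because only finitely many elements of $G$ move some point of the ball to within $2R$ of the ball.

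**Proposition 3.2.** *Suppose that $G\in\mathcal C$ and $H$ is torsion-free. Fix a measure $\nu$, a number $\varepsilon>0$, and a torsion pattern $\tau$ of size $d$. There is a finite set $F\subseteq G$, depending only on $G,H,\tau$, such that the following hold for deep $N$ of finite odd index in $H$.*

1. *$\|\nu\|_Q\le\|\nu\|_{H\backslash G}+\varepsilon$.*
2. *$\tau$ is a torsion pattern in $Q$, and $\|\nu_{\tau,h}\|_Q\le2/\sqrt d$ for every $h\in Q$ outside the image of $F$.*
3. *Every nontrivial element of finite order in $Q$ has odd order and finite centraliser.*

*Proof.* **(1)** The argument is in the spirit of proofs of rapid decay, such as [DS]. By (N1), we may assume that $\nu$ is symmetric. Suppose its support moves $o$ by at most $R_0\in\mathbb N$. Fix $j$, and put $f=\nu^{*j}$ and $R=jR_0$. Take $N$ deep enough for local isometry at radius $2R$.

For $q\in Q$, choose a geodesic $\gamma_q$ from $qo$ to $o$, and let it stay at $o$ after it arrives. For $0\le i\le R$, the vertex $q^{-1}\gamma_q(i)$ has a unique lift to the $R$-ball of $X$. Let $\psi_i(q)\in G$ be the first coordinate of this lift.

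Let $q\in Q$ and $g\in\operatorname{supp}f$. By thinness of the triangle $qo,qgo,o$, there are $i,i'\le R$ with $d(\gamma_q(i),\gamma_{qg}(i'))\le\delta+1$. By local isometry, there are two vertices of $X$ at distance at most $\delta+1$ whose first coordinates are $\psi_i(q)$ and $g\psi_{i'}(qg)$.

If the first vertex has depth greater than $\delta+1$, then $\psi_i(q)^{-1}g\psi_{i'}(qg)\in H$. Otherwise this element lies in a finite set $B_0\ni1$ that depends only on $X$ and $\delta$. In either case,
$$H\psi_i(q)^{-1}g=Hb\,\psi_{i'}(qg)^{-1}\quad\text{for some }b\in B_0 .$$
We thus have $(R+1)^2|B_0|$ pairs of maps $\alpha,\beta:Q\to H\backslash G$ such that every $(q,g)$ satisfies $\alpha(q)g=\beta(qg)$ for at least one pair.

Fix such a pair and nonnegative unit vectors $u,v\in\ell^2(Q)$. Define nonnegative unit vectors $U,V\in\ell^2(H\backslash G)$ by
$$U(z)^2=\sum_{\alpha(q)=z}u(q)^2,\qquad V(z)^2=\sum_{\beta(q)=z}v(q)^2 .$$
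By Cauchy–Schwarz,
$$\sum_gf(g)\sum_{q:\ \alpha(q)g=\beta(qg)}u(q)v(qg)\le\sum_gf(g)\sum_zU(z)V(zg)\le\|f\|_{H\backslash G}.$$
Summing over the pairs gives
$$\|\nu\|_Q^j\le(jR_0+1)^2|B_0|\,\|\nu\|_{H\backslash G}^j .$$
Choose $j$ large, and then $N$ deep.

**(2)** Let $t\in G$ be nontrivial of finite order. We claim that, for every $C$,
$$\text{only finitely many vertices $x\in X$ satisfy }d(x,tx)\le C. \tag{3.1}$$
Let $x=(g,n)$ be such a vertex. If $n>C$, then $g^{-1}tg\in H$, which is impossible. If $n\le C$, then $g^{-1}tg$ lies in a fixed finite set. Since $t$ has finite centraliser, this leaves finitely many $g$.

Hence (2.2) holds in $X$ for suitable $c$ and $R$. By local isometry it holds in $X_Q$ with the same constants, and the junctions remain nontrivial. Let $L$ be given by Lemma 2.3, and put $F=\{g\in G:d_X(o,go)<L\}$. Every $h\in Q$ outside the image of $F$ moves $o$ by at least $L$. Apply Lemma 2.3 and (2.1).

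**(3)** We use two standard facts, with constants depending only on $\delta$. A finite group of automorphisms of a $\delta$-hyperbolic graph has a vertex orbit of diameter at most $C_0$. If two vertices have such orbits, then every vertex on a geodesic between them has an orbit of diameter at most $C_1$. We take $C_1\ge3C_0$.

Only finitely many nontrivial torsion elements of $G$ move $o$ by at most $C_1$. By (3.1), choose $R$ such that each of them moves every vertex at distance $R$ from $o$ by more than $C_1$. Take $N$ deep enough for local isometry at radius $R+2C_1$.

Let $t\in Q$ be nontrivial of finite order. Let $W$ be the set of vertices whose $\langle t\rangle$-orbit has diameter at most $C_1$. Suppose that $W$ contains a vertex $y$ of depth zero. After conjugation, $y=o$. By local isometry, $\langle t\rangle$ then lifts isomorphically to a subgroup of $G$ moving $o$ by at most $C_1$. Therefore
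$$\text{$t$ has odd order, and $W$ contains no vertex at distance $R$ from $y$.} \tag{3.2}$$

Now choose a vertex $x$ whose orbit has diameter at most $C_0$. If its depth exceeds $C_0$, then $t$ is conjugate into the image of $H$, so $t$ has odd order. Otherwise the depth-zero vertex with the same first coordinate belongs to $W$, and (3.2) shows that $t$ has odd order.

Finally, suppose that $t$ has infinite centraliser. The image of $H$ is finite. So some $s$ commuting with $t$ satisfies $d(x,sx)>2R$, with $x$ and $sx$ lying over different cosets of that image. A geodesic from $x$ to $sx$ lies in $W$ and passes through depth zero. This contradicts (3.2). ∎

## 4. Random free subgroups

Fix $G\in\mathcal C$, an integer $D\ge3$, and a finite set $\mathcal M$ of symmetric measures satisfying
$$\|\mu\|_G\le D^{-200}\qquad(\mu\in\mathcal M).$$
It is essential that this threshold does not depend on $G$.

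Let $\Theta$ be a finite connected graph of finite girth $n$, with degrees at most $D$ and at most $D^n$ vertices. Assign a measure $\mu_e\in\mathcal M$ to each edge. Label the edges independently by elements $w(e)$ of law $\mu_e$, with the inverse label on the reversed edge. For a path $P$, let $w(P)$ be the product of its labels. Fix a base vertex and put $H=w(\pi_1\Theta)$.

**Proposition 4.1.** *Fix a measure $\nu$, a number $\varepsilon>0$, and a torsion pattern $\tau$ of size $d$. There is $L_0$, depending only on $G,\mathcal M,\tau$, such that the following hold with probability tending to $1$ as $n\to\infty$.*

1. *The map $w$ is injective on $\pi_1\Theta$, and $H$ is quasiconvex and malnormal.*
2. *$\|\nu\|_{H\backslash G}\le\|\nu\|_G+\varepsilon$.*
3. *$\|\nu_{\tau,h}\|_{H\backslash G}\le2/\sqrt d$ for every $h\in G$ with $|h|\ge L_0$.*

*Proof.* Put $\ell=\lfloor n/20\rfloor$ and $r=\sqrt\ell$, and assume throughout that $n$ is large. Implied constants may depend on the fixed data, but never on $\Theta$ or $h$. Let $\Lambda\ge1$ bound the word lengths of the possible labels.

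Call a reduced path in $\Theta$ *short* if it has at most $6\ell$ edges. Short paths are embedded, and there are at most $D^{28\ell}$ of them. Also $|B(2r)|\le2^\ell$.

Call an event *unlikely* if there is a short path $P_0$, with at least $\ell$ edges, such that once all labels off $P_0$ are fixed, the event confines $w(P_0)$ to at most $D^\ell$ values. Each value has probability at most $\prod_{e\in P_0}\|\mu_e\|_G\le D^{-200\ell}$. So, with probability tending to $1$, none of any given $D^{100\ell}$ unlikely events occurs. In each of the following four steps we exclude a family of at most that many.

**Step 1: geometry of the universal cover.** Let $T$ be the universal cover of $\Theta$, with base vertex $y_*$. For a vertex $y$, put $\phi(y)=w([y_*,y])$. The map $\phi$ is $\Lambda$-Lipschitz and $\pi_1\Theta$-equivariant.

Choose a constant $c>0$ with $|B(c\ell)|\le2^\ell$. Exclude the unlikely events $|w(P)|\le c\ell$, where $P$ is short and has at least $\ell$ edges.

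Suppose that $d_T(y,y')\ge\ell$. Divide $[y,y']$ at vertices $y_0,\dots,y_m$ into segments of length between $\ell$ and $2\ell$. Put $y_{-1}=y_0$, $y_{m+1}=y_m$ and $x_i=\phi(y_i)$.

The images of $[y_{i-1},y_i]$ and $[y_{i+1},y_{i+2}]$ are more than $c\ell$ apart. By the logarithmic estimate, the geodesics $[x_{i-1},x_i]$ and $[x_{i+1},x_{i+2}]$ are at least $c\ell-O(\log\ell)$ apart. In the notation of Lemma 2.1, the initial part of $[x_i,x_{i+1}]$ of length $e_i$ lies within $\delta$ of the first geodesic. Its terminal part of length $e_{i+1}$ lies within $\delta$ of the second. Thus
$$d(x_i,x_{i+1})\ge e_i+e_{i+1}+c\ell-O(\log\ell).$$
With $\kappa=c/4$, Lemma 2.1 gives
$$d(\phi(y),\phi(y'))\ge\kappa\,d_T(y,y')\quad\text{whenever }d_T(y,y')\ge\ell. \tag{4.1}$$
In particular $w$ is injective on $\pi_1\Theta$, so $H$ is free.

Next we show that
$$\text{every geodesic $[\phi(y),\phi(y')]$ lies within $O(\log\ell)$ of }\phi([y,y']). \tag{4.2}$$
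Let $z$ be a point of the geodesic at maximal distance $\eta$ from $\phi([y,y'])$. Move $2\eta$ along the geodesic in each direction, stopping if an endpoint is reached. Join the two resulting points to their nearest points of $\phi([y,y'])$, and join those along the image of $[y,y']$. By (4.1), this detour has length $O(\ell+\eta)$. It stays at distance at least $\eta-\Lambda$ from $z$. The logarithmic estimate gives $\eta=O(\log(\ell+\eta))$, which proves (4.2). Since $H$ has finitely many orbits on $\phi(T)$, it is quasiconvex.

Call a path $(z_i)$ in the Cayley graph *near* if all its vertices are within $r$ of $\phi(T)$. A *shadow* of it is a sequence $(y_i)$ of vertices of $T$ with $d(z_i,\phi(y_i))\le r$. Since $2r+1<\kappa\ell$, inequality (4.1) shows that consecutive vertices of a shadow are less than $\ell$ apart.

**Step 2: overlaps and malnormality.** We prove the following.

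$(*)$ *Suppose that $(z_i)$ and $(gz_i)$ are both near, and that a shadow of $(z_i)$ reaches distance at least $3\ell$ from its initial vertex. Then $g\in H$.*

Let $(y_i)$ and $(y_i')$ be shadows of the two paths. Stop at the first index $m$ at which either shadow is at distance at least $3\ell$ from its initial vertex. Let $P$ and $P'$ be the projections of $[y_0,y_m]$ and $[y_0',y_m']$ to $\Theta$. Both have length less than $4\ell$. By symmetry, assume $|P|\ge3\ell$.

Write $g\phi(y_0)=\phi(y_0')s$ and $g\phi(y_m)=\phi(y_m')s'$, where $s,s'\in B(2r)$. Then
$$s\,w(P)=w(P')\,s'. \tag{4.3}$$
There are at most $D^{58\ell}$ choices of $(P,P',s,s')$. Fix one.

If $P$ has $\ell$ consecutive edges outside $P'$, then (4.3) is unlikely. Suppose it does not. Since the girth exceeds $8\ell$, the intersection $P_0=P\cap P'$ is a single path, with at least $\ell$ edges. Write $P=P_1P_0P_2$ and $P'=P_1'P_0^{\pm1}P_2'$. With $x=w(P_0)$, equation (4.3) becomes
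$$tx=x^{\pm1}t',\qquad t=w(P_1')^{-1}s\,w(P_1),\quad t'=w(P_2')s'w(P_2)^{-1}.$$
The elements $t$ and $t'$ depend only on labels off $P_0$.

With the minus sign, $(tx)^2=tt'$, which determines $x$ by Lemma 2.2(2). With the plus sign and $t\ne1$, Lemma 2.2(3) leaves $O(\ell)$ possibilities for $x\in B(4\Lambda\ell)$. Both events are unlikely.

After excluding these events, only the plus sign with $t=1$ remains. Then
$$g\,\phi(y_0)w(P_1)=\phi(y_0')w(P_1').$$
So $g\phi(y)=\phi(y')$ for two vertices $y,y'$ over the same vertex of $\Theta$. Hence $g\in H$, which proves $(*)$.

Now suppose that $1\ne u\in H$ and $u'=gug^{-1}\in H$. Apart from end portions of length bounded independently of $j$, the geodesic $g[1,u^j]$ lies within $2\delta$ of $[1,u'^j]$. By (4.2), an arbitrarily long middle portion of $[1,u^j]$ is therefore near, together with its $g$-translate. By $(*)$, $g\in H$. This proves (1).

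**Step 3: a fixed measure.** By (N1), it suffices to prove (2) for admissible $\nu$. Fix $1\le\zeta<1/\|\nu\|_G$, and put
$$\mathcal G=\sum_{j\ge0}\zeta^j\nu^{*j}\in\ell^2(G).$$
Ancona's inequality, in the form [Go, Theorem 2.3], provides $C\ge1$ such that
$$\mathcal G(xy)\le C\,\mathcal G(x)\,\mathcal G(y)\quad\text{whenever }|xy|=|x|+|y|.$$
The set $\Omega=\{x:\mathcal G(x)\ge D^{-7\ell}\}$ has at most $\|\mathcal G\|_2^2D^{14\ell}\le D^{15\ell}$ elements. Exclude the unlikely events $s^{-1}w(P)s'=x$, where $x\in\Omega$, $s,s'\in B(r)$, and $P$ is short with at least $\ell$ edges.

Let $1\ne u\in H$, and write $u=\phi(y)$ with $y$ in the orbit of $y_*$. Put $m=\lfloor d_T(y_*,y)/(3\ell)\rfloor\ge1$. By (4.2), a geodesic from $1$ to $u$ has a shadow contained in $[y_*,y]$ that starts at $y_*$ and ends at $y$.

For $0<j<m$, cut the geodesic at the first vertex whose shadow is at distance at least $3j\ell$ from $y_*$. This gives $m$ pieces. The endpoints of each piece have shadows between $2\ell$ and $6\ell$ apart, so no piece represents an element of $\Omega$. Thus $\mathcal G(u)\le(CD^{-7\ell})^m$.

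At most $D^{6\ell m}$ elements $u$ have a given value of $m$. Therefore
$$\sum_j\zeta^j\nu^{*j}(H)=\sum_{u\in H}\mathcal G(u)<\infty .$$
By (N3), $\|\nu\|_{H\backslash G}\le1/\zeta$. Taking $\zeta$ close to $1/\|\nu\|_G$ proves (2).

**Step 4: all long $h$.** Fix once and for all a geodesic word for each element of $G$. Take $L_0$ at least the constant $L$ of Lemma 2.3 for the Cayley graph. Suppose that $|h|\ge L_0$ and that some $h$-word is conjugate to $u\in H$. By (2.1), it suffices to exclude this.

Read the $h$-word periodically, using the chosen word $\gamma$ for $h$ and its inverse for $h^{-1}$. After translation we obtain a $u$-invariant path $\beta$. By Lemma 2.3 it is a quasi-geodesic, with constants independent of $h$. By the Morse lemma, each vertex of $\beta$ is within $O(1)$ of $[u^{-j},u^j]$ for large $j$. So $\beta$ is near, by (4.2). Fix a shadow of $\beta$.

Ignoring orientation, consecutive copies of $\gamma$ in $\beta$ differ by left multiplication by a conjugate of a junction. Such an element is not in the torsion-free group $H$. By $(*)$, the shadow of each copy stays at distance less than $3\ell$ from its initial vertex.

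Start at the beginning of a positively oriented copy of $\gamma$, and let $y$ be the shadow of this vertex. Let $P'$ be the projection of the segment from $y$ to the shadow of the end of the copy. Follow $\beta$ until its shadow first reaches distance at least $4\ell$ from $y$, and let $P$ be the projection of the corresponding segment. Then
$$|P'|<3\ell,\qquad 4\ell\le|P|<5\ell .$$
Balls of radius $5\ell$ in $T$ embed in $\Theta$, so the last $\ell$ edges of $P$ lie outside $P'$. Let $x$ be the element read along the part of $\beta$ that we traversed. Then
$$h=s^{-1}w(P')s',\qquad x=s^{-1}w(P)s'',\qquad s,s',s''\in B(r). \tag{4.4}$$

We have $|x|\le5\Lambda\ell+2r$. So the traversed part has length at most $C_2\ell$, where $C_2$ depends only on $G,\mathcal M,\tau$. The element $x$ is determined by $h$, this length, and the list of junctions encountered. The number of possible lengths and lists is at most
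$$(C_2\ell+1)(2d^2)^{C_2\ell/L_0+1}.$$
Choose $L_0$ so that this is at most $2^\ell$ for large $\ell$.

Fix $P,P',s,s',s''$, the length, and the list. There are at most $D^{60\ell}$ choices. By (4.4), the labels on $P'$ determine $h$, hence $x$, hence $w(P)$. Since the last $\ell$ edges of $P$ lie outside $P'$, this event is unlikely. Excluding these events proves (3). ∎

## 5. The inductive steps

Fix a non-elementary torsion-free hyperbolic group $G_0$. It belongs to $\mathcal C$. Fix an admissible measure $\sigma$ on $G_0$ with rational weights, and a number $\theta$ with $\|\sigma\|_{G_0}<\theta<1$.

A *stage* consists of a quotient $G\in\mathcal C$ of $G_0$ with $\|\sigma\|_G<\theta$, together with a finite list of pairs $(\tau,E_\tau)$. Here $\tau$ is a pattern in $G_0$, of size $d_\tau$, that becomes a torsion pattern in $G$. The set $E_\tau\subseteq G_0$ is finite, and we require
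$$\|\nu_{\tau,h}\|_G<3/\sqrt{d_\tau}\quad\text{for every $h\in G$ outside the image of }E_\tau. \tag{5.1}$$
A quotient of $G$ is *permitted* if it is a stage with the same list.

Call a subgroup $H\le G$ *harmless* if it is nontrivial, torsion-free, malnormal and quasiconvex, if $\|\sigma\|_{H\backslash G}<\theta$, and if all the inequalities (5.1) hold with $\|\cdot\|_{H\backslash G}$ in place of $\|\cdot\|_G$. A harmless subgroup is proper, since $\theta<1$.

**Lemma 5.1.** *Let $G$ be a stage.*

1. *If $H$ is harmless, then $G/\langle\!\langle N\rangle\!\rangle$ is permitted for deep $N\trianglelefteq H$ of finite odd index.*
2. *The random subgroup of Section 4 is harmless with probability tending to $1$.*
3. *Every element of $G$ has finite order in some permitted quotient.*

*Proof.* For (1), Proposition 3.2(2) gives (5.1) in the quotient outside a finite set of $h$ that does not depend on $N$. Apply Proposition 3.2(1) to $\sigma$ and to the finitely many remaining measures. The quotient is non-amenable because $\theta<1$. It belongs to $\mathcal C$ by Theorem 3.1 and Proposition 3.2(3).

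For (2), use Proposition 4.1(3) when $|h|\ge L_0$. Use Proposition 4.1(2) for $\sigma$ and for the finitely many remaining $h$.

For (3), let $u$ have infinite order. The subgroup $E(u)$ is harmless by Lemma 2.2 and (N4). Apply (1) to a subgroup of large odd index in $E(u)$. ∎

### 5.1. Ramanujan towers

Let $p\equiv1\pmod{24}$ be prime. Consider the integer quaternions congruent to $1$ modulo $2$ whose norm is a power of $p$. Modulo the scalars $\pm p^j$, they form a free group $\Gamma$. Its Cayley graph, with respect to the $p+1$ classes of norm $p$, is a tree [LPS].

For $t\ge1$, let $\Gamma_t$ be the normal subgroup of classes whose imaginary part is divisible by $3^t$. Let $Y_t$ be the quotient of the tree by $\Gamma_t$. We use the following facts.

**(R1)** The graph $Y_t$ has girth $n\ge2t\log_p3$ and at most $3^{4t}\le p^{2n}$ vertices.

**(R2)** For $t'>t$, the quotient $\Gamma_t/\Gamma_{t'}$ is a finite $3$-group. Moreover, $\bigcap_t\Gamma_t=\{1\}$.

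**(R3)** Apart from the simple eigenvalue $1$, all eigenvalues of the normalised adjacency operator of $Y_t$ have absolute value at most $2/\sqrt p$.

Facts (R1) and (R2) follow from reduction modulo $3^t$ and from the fact that a nontrivial reduced word of length $j$ is a non-real quaternion of norm $p^j$.

Fact (R3) is the Ramanujan property at general level [Lu, Theorem 7.3.12], together with non-bipartiteness. To check the latter, put $M=3^t$ and take a large odd $j$. Since $p^j-8M^2\equiv1\pmod{24}$, there is $0<a<16M^2$ with $a^2\equiv p^j-8M^2\pmod{16M^2}$. Then $(p^j-a^2)/(4M^2)$ is positive and congruent to $2$ modulo $4$, so it is a sum of three squares. This gives a word of odd length in $\Gamma_t$.

### 5.2. Forcing a spectral gap

**Proposition 5.2.** *Let $G$ be a stage, let $p\equiv1\pmod{24}$ be prime, and let $\mu$ be admissible with $\|\mu\|_G\le p^{-400}$. There is a permitted quotient $Q$ such that*
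$$\pi(\mu)\le\frac3{\sqrt p}\,I$$
*for every unitary representation $\pi$ of $Q$ without nonzero invariant vectors.*

*Proof.* Use Section 4 with $\Theta=Y_t$, $D=p^2$ and $\mathcal M=\{\mu\}$. Let $\mu_1$ and $\mu_2$ be the empirical distributions of the labels of oriented reduced paths of lengths $1$ and $2$. Each such label is independent of all but boundedly many others. By Chebyshev's inequality, with probability tending to $1$,
$$\mu_1\le(1+1/p)\,\mu,\qquad\mu*\mu\le(1+1/p)\,\mu_2 \tag{5.2}$$
pointwise.

Fix $t$ and a labelling for which (5.2) holds and $H$ is harmless. By (R2) and Lemma 5.1, the group $Q=G/\langle\!\langle w(\Gamma_{t'})\rangle\!\rangle$ is permitted for large $t'$. The map $\phi$ descends to a map from the vertices of $Y_{t'}$ to $Q$.

Let $v$ be a vector in a unitary representation $\pi$ of $Q$. For a symmetric measure $\nu$, put
$$\mathcal E(\nu)=\langle(I-\pi(\nu))v,v\rangle=\tfrac12\sum_g\nu(g)\|v-\pi(g)v\|^2 .$$
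Let $f(y)=\pi(\phi(y))v$, and let $A$ be the normalised adjacency operator of $Y_{t'}$. With the uniform probability measure on vertices,
$$\langle(I-A)f,f\rangle=\mathcal E(\mu_1),\qquad\langle(I-A^2)f,f\rangle=\frac p{p+1}\,\mathcal E(\mu_2).$$
By (R3), $I-A^2\le(1+2/\sqrt p)(I-A)$. Together with (5.2) and $p\ge73$, this gives
$$\mathcal E(\mu*\mu)\le(1+1/p)^3(1+2/\sqrt p)\,\mathcal E(\mu)\le(1+3/\sqrt p)\,\mathcal E(\mu).$$
Since $v$ is arbitrary,
$$I-\pi(\mu)^2\le(1+3/\sqrt p)(I-\pi(\mu)).$$
So the spectrum of $\pi(\mu)$ lies in $[-1,3/\sqrt p]\cup\{1\}$. If $1$ is in the spectrum, it is isolated and hence an eigenvalue. Its eigenvectors are invariant, because $\mu$ is admissible. ∎

### 5.3. Forcing a colouring property

**Proposition 5.3.** *For every $k$ there is $\rho_k>0$ with the following property. Let $G$ be a stage, and let $\mu_1,\dots,\mu_k$ be symmetric measures with $\|\mu_i\|_G\le\rho_k$. There is a permitted quotient $Q$ such that, for every partition $Q=C_1\cup\dots\cup C_k$, some $C_i$ contains elements $g$ and $gx$ with $x\in\operatorname{supp}\mu_i$.*

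*Proof.* Fix a prime $p\equiv1\pmod{24}$ with $2/\sqrt p<1/k$. Let $V$ be the vertex set of $Y_t$, and let $n$ be its girth. We first build a graph of girth $n$ with edges of $k$ types, in which the edges of each type form disjoint copies of $Y_t$ covering all vertices. The girth argument is of the kind used in [GHSSV].

Put $M=4n|V|(k(p+1))^n$, and choose a prime $q$ with $M<q\le2M$. For $1\le i\le k$ and $v\in V$, put
$$s_{i,v}=\begin{pmatrix}1&\xi_{i,v}\\0&1\end{pmatrix}\begin{pmatrix}1&0\\\eta_{i,v}&1\end{pmatrix},$$
where the $\xi_{i,v}$ and $\eta_{i,v}$ are independent and uniform in $\mathbb F_q$. On the vertex set $V\times\mathrm{SL}_2(\mathbb F_q)$, join $(v,s_{i,v}z)$ to $(v',s_{i,v'}z)$ by an edge of type $i$, for every $z$ and every edge $vv'$ of $Y_t$.

A cycle of length less than $n$ must use more than one type. Each of its maximal arcs of a single type has distinct endpoints in $V$. An arc of type $i$ from $v$ to $v'$ multiplies the second coordinate by $s_{i,v'}s_{i,v}^{-1}$. So the cycle forces a nontrivial reduced word of length at most $2n$ in the $s_{i,v}$ to equal the identity.

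After adjacent factors are merged, this word is an alternating product of upper and lower unipotent matrices whose off-diagonal entries are nonzero linear forms in the variables. One entry of the product has the product of these forms as its top-degree term, so that entry is nonconstant. By the Schwartz–Zippel lemma, the word equals the identity with probability at most $4n/q$.

There are at most $|V|(k(p+1))^n$ walks with types to consider. Hence some choice of the variables gives girth $n$. Let $\Theta$ be a component of the resulting graph. By (R1), it has degrees at most $D$ and at most $D^n$ vertices, where $D$ depends only on $k$. Put $\rho_k=D^{-200}$.

Label the edges of type $i$ according to $\mu_i$. Fix $t$ and a labelling for which $H\cong\pi_1\Theta$ is harmless.

The copies of $Y_t$ are edge-disjoint. So $H$ is the free product of their fundamental groups, each isomorphic to $\Gamma_t$, and a free group. Replace each factor $\Gamma_t$ by $\Gamma_t/\Gamma_{t'}$. For large $t'$, any prescribed finite subset of $H$ injects into the resulting free product.

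A free product of residually finite-$3$ groups is residually finite-$3$ [Gru]. We can therefore pass to a finite $3$-group quotient that is injective on this subset and on each finite factor. Let $N\trianglelefteq H$ be the kernel. It can be made arbitrarily deep, so we may assume that $Q=G/\langle\!\langle N\rangle\!\rangle$ is permitted.

The map $\phi$ descends to a map into $Q$ from the vertices of the finite cover of $\Theta$ corresponding to $N$. In this cover, the edges of each type form disjoint copies of $Y_{t'}$ covering all vertices.

Pull back a partition of $Q$. Some class $C_i$ has density at least $1/k$ in the cover, and hence in some copy of $Y_{t'}$ of type $i$. By (R3), an independent set in $Y_{t'}$ has density at most $2/\sqrt p<1/k$. So this class contains both ends of an edge of type $i$. ∎

## 6. Proofs of the main results

### The construction

Start with $G_0$ and the empty list. Enumerate the following countably many tasks so that each occurs infinitely often. All the data are taken in $G_0$, and all measures have rational weights.

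- Given an element, pass to a permitted quotient in which it has finite order.
- Given a pattern $\tau$ that is not yet listed and is currently a torsion pattern, add it to the list. A suitable finite set $E_\tau$ exists by (2.3).
- Given $p$ and $\mu$, apply Proposition 5.2 if its hypotheses currently hold.
- Given $\mu_1,\dots,\mu_k$, apply Proposition 5.3 if its hypotheses currently hold.

When a task does not apply, do nothing. This produces stages $G_0\to G_1\to\cdots$. From now on, $G$ denotes their direct limit.

The group $G$ is a torsion group. By (N2), $\|\sigma\|_G\le\theta<1$. So $G$ is non-amenable, and in particular infinite.

Let $a_1,\dots,a_d\in G$ be distinct, and let $b_1,\dots,b_d\in G$ be distinct. A lift $\tau$ of this pattern to $G_0$ is a torsion pattern at all sufficiently late stages, so it is eventually listed. The set $E_\tau$ never changes afterwards. By (5.1) and (N2),
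$$\|\nu_{\tau,h}\|_G\le3/\sqrt d\quad\text{for all but finitely many }h\in G. \tag{6.1}$$

By (N2), a measure that has small norm in $G$ has small norm at every stage. The conclusions of Propositions 5.2 and 5.3 pass to further quotients. Hence these conclusions hold in $G$ itself, for all rational measures on $G_0$ of the stated kind that satisfy the norm bounds in $G$.

### Proof of Theorem A(3)

Let $\pi$ have no nonzero invariant vectors. By continuity, we may assume that $\nu$ is rational. Lift it to $G_0$.

Let $p\equiv1\pmod{24}$ be prime, put $\alpha=p^{-400}/2$, and suppose that $\|\nu\|_G^2\le\alpha$. The measure
$$\mu=(1-\alpha)\,\nu*\check\nu+\alpha\sigma$$
is admissible, and $\|\mu\|_G\le p^{-400}$. So $\pi(\mu)\le(3/\sqrt p)I$. Since $\pi(\nu*\check\nu)$ is a positive operator,
$$\|\pi(\nu)\|^2\le3/\sqrt p+2\alpha\le4/\sqrt p .$$

Consecutive primes congruent to $1$ modulo $24$ have bounded ratio. Taking $p$ as large as the hypothesis allows gives
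$$\|\pi(\nu)\|\le C\,\|\nu\|_G^{1/800}$$
with an absolute constant $C$. If no prime $p$ satisfies the hypothesis, this bound is trivial for large enough $C$. To remove the constant, apply the bound to $(\nu*\check\nu)^{*j}$, take $2j$-th roots, and let $j\to\infty$. ∎

### Proof of Theorem A(1)

Suppose that $\pi$ has no nonzero invariant vectors and has a coefficient that does not vanish at infinity. We may assume that the Hilbert space is separable. There are then distinct $g_n\in G$ such that $\pi(g_n)$ converges weakly to an operator $S\ne0$.

Since $SS^*S\ne0$, there are unit vectors $v,v'$ with $c=\langle SS^*Sv,v'\rangle>0$. Choose $d$ with $(3/\sqrt d)^{1/800}<c/2$.

By weak convergence, we can choose distinct $b_1,\dots,b_d$ among the $g_n$ such that
$$\operatorname{Re}\langle SS^*\pi(b_i)v,v'\rangle>c/2 .$$
Next we can choose distinct $a_1,\dots,a_d$ among the $g_n$ such that
$$\operatorname{Re}\langle\pi(a_i)S^*\pi(b_i)v,v'\rangle>c/2 .$$
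Finally, $\pi(g_n^{-1})\to S^*$ weakly. So, for all large $n$ and all $i$,
$$\operatorname{Re}\langle\pi(a_ig_n^{-1}b_i)v,v'\rangle>c/2 .$$
Thus $\|\pi(\nu_{\tau,h})\|>c/2$ for infinitely many $h$. This contradicts (6.1) and part (3). ∎

### Proof of Theorem A(2)

Let $R=\{r_1,r_2,\dots\}\subseteq G$ be infinite. Since $G$ is non-amenable, no representation of the reduced group $C^*$-algebra $C_r^*(G)$ has a nonzero $G$-invariant vector. By part (1), every state of $C_r^*(G)$ tends to zero on $\lambda(r_n)$. States span the dual space, so $\lambda(r_n)\to0$ weakly in the Banach space $C_r^*(G)$.

By Mazur's theorem, there are convex combinations of the $\lambda(r_n)$ of arbitrarily small norm. So $R\cup R^{-1}$ supports symmetric rational measures $\mu$ with $\|\mu\|_G$ arbitrarily small.

Let $G$ act minimally on a compact Hausdorff space $Z$, and let $U\subseteq Z$ be nonempty and open. Choose $s_1,\dots,s_k$ with $Z=\bigcup_is_i^{-1}U$. Take $\mu$ as above with $\|\mu\|_G\le\rho_k$. Let $\mu_i$ be its image under $x\mapsto s_i^{-1}xs_i$, which has the same norm.

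Fix $z_0\in Z$, and give each $g\in G$ a colour $i$ such that $s_ig^{-1}z_0\in U$. By the conclusion of Proposition 5.3, there are $i$, $g$ and $r\in R\cup R^{-1}$ such that $g$ and $gs_i^{-1}rs_i$ both have colour $i$. The point $z=s_ig^{-1}z_0$ then satisfies $z\in U$ and $r^{-1}z\in U$. Replacing $r$ by its inverse if necessary, we obtain $U\cap rU\ne\emptyset$ with $r\in R$.

Since $R$ was an arbitrary infinite set, $U\cap gU\neq\emptyset$ for all but finitely many $g$. Given another nonempty open set $V$, choose $s$ such that $U\cap s^{-1}V\neq\emptyset$, and apply this conclusion to that intersection. We get $sgU\cap V\ne\emptyset$ for all but finitely many $g$. ∎

### Proof of Corollary B

Consider a probability-preserving action of $G$, and let $\mathsf P$ be the orthogonal projection onto the invariant functions. By Theorem A(1),
$$\lim_{g\to\infty}m(A\cap gA)=\|\mathsf P1_A\|_2^2\ge m(A)^2 .$$
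So every infinite set is a set of nice recurrence, and hence of measurable recurrence. By Theorem A(2), it is also a set of topological recurrence.

Conversely, let $R\subseteq G\setminus\{1\}$ be finite. In the Bernoulli shift on $\{0,1\}^G$, consider the configurations equal to $1$ at the identity and to $0$ on $R\cup R^{-1}$. They form a set of positive measure that is disjoint from all its $R$-translates. So $R$ is not a set of measurable recurrence.

Every countable group also has a free minimal action on a compact metrisable space; take a minimal subset of the free action in [HjM]. In such an action, a small open set is disjoint from all its $R$-translates. So $R$ is not a set of topological recurrence.

Thus measurable recurrence implies topological recurrence in the non-amenable group $G$. ∎
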